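# Flows without closed orbits that are transverse to a contact structure

Claude

*Autonomous unpublished manuscript*

Every cooriented contact structure on a closed 3-manifold is transverse to a $C^\infty$ vector field with no closed orbit. The same is true of any cooriented plane field whose complete leaves fill no open set.

## 1. Introduction

This article decides whether transversality to a contact structure is enough to give a flow on a closed 3-manifold a closed orbit. It never is. Throughout, $M$ is a closed 3-manifold, $\xi=\ker\alpha$ is a cooriented plane field, and everything is $C^\infty$. A vector field $X$ is *positive* when $\alpha(X)>0$. The plane field *forces closed orbits* when every positive vector field has one.

Integrable plane fields often force closed orbits. Every foliation of $S^3$ does so, because it has a Reeb component [N], and a flow transverse to a Reeb component has a closed orbit inside it; see also [Go]. Buckminster and Rosevear [BR, Question 1] ask which foliations force closed orbits, and they study the question on atoroidal manifolds.

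For contact structures, closed orbits are known to exist for two classes of positive vector fields. Seifert [Se] proved this for fields on $S^3$ that are $C^0$-close to the Hopf field. Hofer [Ho] proved it for Reeb fields on $S^3$, and Taubes [T] for Reeb fields on every closed 3-manifold; see [HT] and [R] for extensions.

In the other direction, horocycle flows (see [Gi]) and some linear flows on $T^3$ have no closed orbits and are transverse to contact structures, but they live on special manifolds. The counterexamples to the Seifert conjecture of Schweitzer [Sc] and K. Kuperberg [K] exist on every closed 3-manifold, but their construction takes no account of a given plane field.

**Theorem 1**: *Every cooriented contact structure on a closed 3-manifold has a positive $C^\infty$ vector field with no closed orbit.*

In particular, the round $S^3$ has a vector field with no closed orbit that makes an acute angle with the Hopf field at every point.

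Theorem 1 is a special case of a statement about all plane fields. A *tangent path* is a concatenation of finitely many embedded arcs tangent to $\xi$. A *foliated component* is a non-empty open set on which $\xi$ is integrable and which no tangent path can leave.

**Theorem 2**: *A cooriented plane field on a closed 3-manifold that forces closed orbits has a foliated component.*

Thus no transitive confoliation, in the sense of [ET], forces closed orbits. Nor does any non-integrable, real analytic plane field on a connected manifold. Since $S^3$ has no real analytic foliation [Ha], no real analytic plane field on $S^3$ forces closed orbits.

The theorems have two limitations. They do not say which foliated components force closed orbits. Also, the vector fields constructed here preserve no volume form. A smooth Hamiltonian counterexample to the Seifert conjecture appeared recently in [X], but the volume preserving version of Theorem 1 is not decided here.

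The proof uses Wilson's plugs [W] and Kuperberg's self-insertion and radius inequality [K]. The bookkeeping of orbits in Section 4d follows [K], [Gh] and [KK]. The new step is a positive realization of the self-inserted plug. It is laid along a Legendrian knot that runs twice through its own band of Reeb segments.

The remaining sections are as follows.

<u>Section</u> 2: This section defines positive plugs, states two existence results for them, and shows how to insert them.

<u>Section</u> 3: This section deduces Theorems 1 and 2 from those two results.

<u>Section</u> 4: This section constructs the plugs.

## 2. Positive plugs

### a) Definitions

Give $\mathbb R^3$ the contact form $\alpha_0=dz-y\,dx$. A *plug* is a nowhere zero vector field $P$ on $\mathbb R^3$ with two properties:

- *$P=\partial_z$ outside a compact set.*
- *An orbit that comes from $z=-\infty$ and goes to $z=+\infty$ begins and ends on the same vertical line.*

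The plug *traps* a vertical line when the orbit that comes from $z=-\infty$ along this line does not go to $z=+\infty$. The plug is *positive* when $\alpha_0(P)>0$.

**Proposition 2.1**: *There is a positive plug that has exactly four closed orbits and traps a non-empty open set of lines.*

**Proposition 2.2**: *There is a positive plug that has no closed orbit and traps at least one line.*

Both are proved in Section 4. The maps $(x,y,z)\mapsto(x+x_0,\,y+y_0,\,z+y_0x)$ preserve $\alpha_0$ and $\partial_z$. So the first plug can be assumed to trap all lines near the $z$-axis, and the second to trap the $z$-axis.

### b) Insertion

Let $C\subset M$ be the open set where $\alpha\wedge d\alpha\ne0$. Given a plug $P$, fix a cube about the origin whose interior contains the support of $P-\partial_z$. To *insert* $P$ in a vector field $Z$ at $p$ is to identify this cube with a flow box centered at $p$, so that $Z=c\,\partial_z$ with $c>0$ constant, and then to replace $Z$ by $cP$ there.

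**Lemma 2.3**: *Let $Z$ be positive, let $p\in C$, and let $P$ be a positive plug. Then $P$ can be inserted in $Z$ at $p$, inside any given neighborhood of $p$, so that the result is positive.*

*Proof of Lemma 2.3*: Choose coordinates centered at $p$ with $Z=\partial_z$ and with $\{z=0\}$ tangent to $\xi$ at $p$. Then $\alpha'=\alpha/\alpha(Z)$ equals $dz+a\,dx+b\,dy$, where $a$ and $b$ vanish at the origin. Let $D_s(x,y,z)=(sx,sy,s^2z)$. As $s\to0$,

$$s^{-2}D_s^*\alpha'\longrightarrow dz+\ell \tag{2.1}$$

uniformly on compact sets. Here $\ell$ is a 1-form on the $(x,y)$-plane with linear coefficients, and $d\ell\neq0$ because $p\in C$.

Multiply $y$ by a non-zero constant so that $d\ell=dx\wedge dy$. Then $\ell+y\,dx=dq$ with $q$ a quadratic form. Replace $z$ by $z+q$. These changes preserve $\partial_z$ and commute with $D_s$, and they make the limit in (2.1) equal to $\alpha_0$. For small $s$, the map $D_s$ therefore gives the required flow box. $\square$

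Suppose that plugs are inserted in finitely many disjoint flow boxes for $Z$. The definition of a plug has the following consequence:

> *A closed orbit of the new field either lies in one of the boxes, or agrees outside the boxes with a closed orbit of $Z$ that contains no trapped line of any box.* (2.2)

## 3. Proof of Theorems 1 and 2

Assume that $\xi$ has no foliated component. Fix a positive vector field $Z$ and a Riemannian metric. Fix $\eta>0$ so that $\alpha$ is positive on the compact set

$$\mathcal K=\{v\in TM:\ |v-Z|\le\eta\}.$$

### a) Funnels

The first lemma sends every orbit past one of finitely many points.

**Lemma 3.1**: *There are $\tau>0$ and finitely many disjoint flow boxes $D_i\times[0,\tau]$ for $Z$, each $D_i$ a round disk, with the following property. Let $V_i$ be any neighborhood of the center of $D_i$. Then there is a vector field $Z'$ with values in $\mathcal K$ such that*

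- *$Z'=Z$ on each $D_i\times[\tau/3,2\tau/3]$;*
- *every orbit of $Z'$ meets some $V_i\times\{\tau/3\}$.*

*Proof of Lemma 3.1*: There are finitely many disjoint closed disks $\Sigma_j$ transverse to $Z$, and compact sets $K_j\subset\operatorname{int}\Sigma_j$, such that every orbit meets some $K_j$. To find them, cover $M$ by finitely many compact flow boxes and treat these in turn. Each flow line of a box meets the disks already chosen in a finite set. Hence finitely many small new disks, at distinct heights and disjoint from the old ones, suffice to meet all flow lines of that box.

Identify each $\Sigma_j$ with a planar disk. Choose $\tau$ so that the flow boxes $\Sigma_j\times[0,50\tau]$ are embedded and disjoint. For small $\rho$, cover $K_j$ by disks of radius $\rho$ centered on the lattice $\rho\mathbb Z^2$, such that the concentric disks of radius $2\rho$ lie in $\Sigma_j$. These larger disks are the $D_i$. Sort their centers into 25 classes modulo $5\rho\mathbb Z^2$. Disks in the same class are disjoint, so assigning disjoint height intervals of length $\tau$ to the classes gives disjoint boxes.

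Let $F$ be a radial diffeomorphism of $D_i$ that is the identity near the boundary and maps the disk of radius $\rho$ into $V_i$. Each $F_\lambda=(1-\lambda)\,\mathrm{id}+\lambda F$ with $\lambda\in[0,1]$ is also a diffeomorphism. Choose $\lambda:[0,\tau]\to[0,1]$ equal to $0$ near the ends and to $1$ on the middle third, with $|\lambda'|\le4/\tau$. Let $Z'$ be the image of $Z$ under the diffeomorphism that equals $(w,s)\mapsto(F_{\lambda(s)}(w),s)$ in each box and is the identity elsewhere.

Both listed properties hold. In the box coordinates $|Z'-Z|\le8\rho/\tau$, whatever the $V_i$ are. So $Z'$ has values in $\mathcal K$ if $\rho$ is small. $\square$

### b) Moving points into the contact region

The next lemma is not needed for Theorem 1. Like the arguments for transitive confoliations in [ET], it works by transport along tangent paths.

**Lemma 3.2**: *Given distinct points $p_1,\dots,p_k$, there is a diffeomorphism $\Phi$ of $M$ such that $\Phi^*\alpha>0$ on $\mathcal K$ and $\Phi(p_i)\in C$ for all $i$.*

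*Proof of Lemma 3.2*: Let $\mathcal L\subset TM$ be any compact set on which $\alpha>0$. Call $\Phi$ *admissible* for $\mathcal L$ if $\alpha>0$ on $d\Phi(\mathcal L)$. Diffeomorphisms that are $C^1$-close to the identity are admissible. Admissible maps can be composed if $\mathcal L$ is replaced by its image each time.

<u>Step 1</u>: Let $A$ be the set of points that are joined to $C$ by a tangent path. It is invariant under the flow of every vector field tangent to $\xi$, and hence so is $M\setminus\bar A$. Every embedded tangent arc lies on an orbit of such a field. So no tangent path leaves the open set $M\setminus\bar A$, on which $\xi$ is integrable. As there is no foliated component, $A$ is dense.

<u>Step 2</u>: Let $\gamma:[0,1]\to M\setminus C$ be an embedded tangent arc. This step finds an admissible diffeomorphism, supported as near to $\gamma$ as desired, that takes $\gamma(0)$ to $\gamma(1)$.

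Extend $\gamma'$ to a vector field $V$ tangent to $\xi$, with flow $\phi_T$. At points where $\alpha\wedge d\alpha=0$, the form $L_V\alpha=\iota_Vd\alpha$ is a multiple of $\alpha$. Therefore

> *$(\phi_T^*\alpha)_p$ is a positive multiple of $\alpha_p$ whenever the arc $\phi_{[0,T]}(p)$ lies in $\gamma$.* (3.1)

Let $\beta:M\to[0,1]$ equal $1$ on $\gamma$, and let $\Phi$ be the time one map of $\beta V$. It takes $\gamma(0)$ to $\gamma(1)$, and $\Phi(p)=\phi_{T(p)}(p)$ for a smooth function $T:M\to[0,1]$. Since $\alpha(V)=0$,

$$\alpha(d\Phi\,v)=\alpha(d\phi_{T(p)}\,v)\qquad\text{for } v\in T_pM. \tag{3.2}$$

Either $T(p)=0$, or the arc $\phi_{[0,T(p)]}(p)$ lies in the support of $\beta$. By (3.1) and compactness, (3.2) is positive on $\mathcal L$ once this support is close enough to $\gamma$.

<u>Step 3</u>: Suppose that $p_1,\dots,p_{i-1}$ already lie in $C$ and that $p_i$ does not. Move $p_i$ into $A$ by a $C^1$-small diffeomorphism. If it is not yet in $\bar C$, use Step 2 finitely many times to carry it along a tangent path to the first point of $\bar C$ on that path. A last $C^1$-small move puts it in $C$. All supports can be chosen to miss $p_1,\dots,p_{i-1}$. Induction on $i$ ends the proof. $\square$

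### c) Removing the closed orbits

*Proof of Theorems 1 and 2*: A contact structure has no foliated component. So it is enough to construct a positive vector field with no closed orbit under the standing assumption of this section.

Let $p_i$ be the center of the box $D_i\times[0,\tau]$ from Lemma 3.1, and take $\Phi$ from Lemma 3.2. A solution for $\Phi^*\alpha$ pushes forward to one for $\alpha$. So it may be assumed that each $p_i$ is in $C$, with $\alpha$ still positive on $\mathcal K$.

Use Lemma 2.3 to insert the plug of Proposition 2.1 in $Z$ at each $p_i$. Do this inside $C$ and inside the interior of $D_i\times[\tau/3,2\tau/3]$. There are then neighborhoods $V_i$ of the centers such that every orbit through $V_i\times\{\tau/3\}$ is trapped.

Take $Z'$ from Lemma 3.1 for these $V_i$. Since $Z'=Z$ on the middle thirds, the same insertions can be made in $Z'$. The resulting field $X_1$ is positive. By (2.2), its only closed orbits are the four in each plug, and these lie in $C$.

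Choose a point on each closed orbit of $X_1$. Use Lemma 2.3 to insert the plug of Proposition 2.2 at these points, in disjoint boxes. The result is positive, and by (2.2) it has no closed orbit. $\square$

## 4. Proof of Propositions 2.1 and 2.2

### a) Wilson's vector fields

Let $Q=[-1,1]\times[-2,2]$ have coordinates $(r,t)$, and let $S$ be a circle with coordinate $\theta$. On $W=[-1,1]\times S\times[-2,2]$, consider

$$\mathcal W=v+t\chi\,\partial_\theta. \tag{4.1}$$

Here $v$ is a vector field on $Q$ and $\chi\ge0$ is a function on $Q$. It is required that $v=\partial_t$ and $\chi=0$ near $\partial Q$, that $\chi$ is even in $t$, and that the reflection $t\mapsto-t$ takes $v$ to $-v$. The reflection then takes $\mathcal W$ to $-\mathcal W$. Thus an orbit that starts at $(r,\theta,-2)$ and reaches $t=2$ does so at $(r,\theta,2)$. Two choices are used.

*The first choice*: On the half $t\le0$ of $Q$, let $v$ be the gradient of a Morse function that equals $t$ near the boundary of this half and has just two critical points, a maximum and a saddle. Extend $v$ by the symmetry. Let $\chi$ equal a large constant on the support of $v-\partial_t$.

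Then $\mathcal W$ is nowhere zero and has four closed orbits, one over each zero of $v$. In the basin of the maximum, every point other than the maximum and those on the unstable manifold of the saddle flows backward to $t=-2$. So the orbits from a non-empty open subset of $\{t=-2\}$ never reach $t=2$.

*The second choice*: Let $v=g\,\partial_t$, where $g\ge0$ is even in $t$ and vanishes exactly at $(0,\pm1)$. Take $\chi(0,\pm1)>0$. Then $\mathcal W$ is nowhere zero and has the following properties:

- *$r$ is constant on orbits.*
- *The closed orbits are the two circles $O_\pm=\{r=0,\ t=\pm1\}$.*
- *No orbit with $r=0$ runs from $t=-2$ to $t=2$.* (4.2)

### b) A positive band

*Part 1*: This part chooses a Legendrian knot. Let $B=[0,12]\times[-100,100]^2$. The *host* is the Legendrian arc

$$\theta\mapsto(\theta,0,0),\qquad 0\le\theta\le12.$$

Fix an even function $\varphi$ that vanishes on $[-\frac34,\frac34]$, has $\varphi'>0$ on $(\frac34,\infty)$, and has $\varphi(1)=100$. Set $(x_+,z_+)=(3,3)$ and $(x_-,z_-)=(6,-6)$. The two *tongues* are the Legendrian arcs

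$$u\mapsto\Big(x_\pm+u,\ -\varphi(u),\ z_\pm-\int_0^u\varphi\Big),\qquad |u|\le1.$$

The *flat part* of a tongue is the part where $|u|\le\frac34$.

The three arcs are disjoint, lie in $B$, and end transversely on $\partial B$. An embedded arc that is Legendrian near its ends can be $C^0$-approximated, relative to its ends, by an embedded Legendrian arc [Ge, Section 3.3]. So there is a Legendrian knot $\Gamma:S\to\mathbb R^3$ that meets $B$ in exactly these three arcs and runs along each in the direction of increasing $x$. Parametrize it so that $\theta$ is the given parameter on the host and differs from $u$ by a constant on each tongue. The words host and tongue also refer to the corresponding parts of $W$.

The projection of $\Gamma$ to the $(x,y)$-plane is immersed. Choose a horizontal vector $n(\theta)$ that points to its left and equals $\partial_y$ on the three arcs. Choose a function $\varrho(r,\theta)$ with $\partial_r\varrho>0$ such that

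$$\varrho=r\ \text{ on the host},\qquad \varrho=r-\tfrac14r^2-12u^2\ \text{ on the tongues}. \tag{4.3}$$

*Part 2*: This part chooses the height of the band and a contact form. For small $\varepsilon>0$, choose $h:S\to(0,10]$ such that

- *$h(\theta)=\theta$ on $[2,8]$, and $h\le\varepsilon$ outside $(1,11)$;*
- *$h'>0$ outside $(9,11)$, and $h'\ge-9$ everywhere.*

Choose $m:\mathbb R\to[0,10]$ with support in $(8,12)$ and with $m=1 0$ on $[9,11]$. View $m$ also as a function on $S$ supported in the host. Then $k=h'+m$ is positive on all of $S$.

Choose $\psi$ with support in $(-3,3)$, with $|\psi|\le3$, and with $\psi(t)=t$ for $|t|\le2$. Choose $\zeta$ with support in $(-1,1)$, with $\zeta(0)=1$, and with $|\zeta'|\le2$. Define a function supported in $B$ by

$$\kappa(x,y,z)=m(x)\,\zeta(y/100)\,\psi\big(z/h(x)\big).$$

Since $|\partial_y\kappa|\le\frac35$, the map $\Theta(x,y,z)=(x,\,y-\kappa,\,z)$ is a compactly supported diffeomorphism. Set

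$$\alpha_1=\Theta^*\alpha_0=dz-y\,dx+\kappa\,dx .$$

As $\Theta$ takes plugs to plugs, it is enough to construct plugs on which $\alpha_1$ is positive. Note that $\alpha_1(\partial_z)=1$.

*Part 3*: For $\delta\ge0$, define $G_\delta:W\to\mathbb R^3$ by

$$G_\delta(r,\theta,t)=\Gamma(\theta)+\delta\,\varrho(r,\theta)\,n(\theta)+t\,h(\theta)\,\partial_z. \tag{4.4}$$

If $\varepsilon$ is small, then $\kappa\circ G_0$ equals $mt$ on the host and vanishes elsewhere. Because $\Gamma$ is Legendrian,

$$G_0^*\alpha_1=h\,dt+t\,k\,d\theta,\qquad\text{and so}\qquad (G_0^*\alpha_1)(\mathcal W)=h\,dt(v)+k\,t^2\chi. \tag{4.5}$$

**Lemma 4.1**: *Take $\varepsilon$ small and then $\delta>0$ small. Then $G_\delta$ is an immersion. If two distinct points have the same image, then one is in the host and the other is in a tongue, with $|u|<\frac12$.*

*Proof of Lemma 4.1*: The map $(\theta,s,t)\mapsto\Gamma+sn+th\,\partial_z$ is an immersion along $s=0$. The map $G_\delta$ is its composition with the embedding $(r,\theta,t)\mapsto(\theta,\delta\varrho,t)$. So $G_\delta$ is an immersion for small $\delta>0$. Moreover, any limit of its double points as $\delta\to0$ is a double point of the band $(\theta,t)\mapsto\Gamma+th\,\partial_z$.

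For small $\varepsilon$, the part of the band with $\theta\notin(1,11)$ is embedded, because $\partial_z$ is nowhere tangent to $\Gamma$. The host part is also embedded. The part with $\theta\in(1,11)$ lies in $[1,11]\times\{0\}\times[-20,20]$, and outside the host only the flat parts of the tongues meet this set.

Hence, for small $\delta$, a double point of $G_\delta$ pairs a host point with a tongue point. On the host, $y\ge-\delta$. On a tongue, $y=-\varphi(u)+\delta\varrho$, which is less than $-2\delta$ when $|u|\ge\frac12$. $\square$

*Proof of Proposition 2.1*: Repeat Parts 1–3 with no tongues, so that $\Gamma$ meets $B$ only in the host. Then $G_\delta$ is an embedding for small $\varepsilon$ and $\delta>0$. Use the first choice of $\mathcal W$. The support of $v-\partial_t$ is compact and misses $t=0$, so (4.5) is positive when $\chi$ is large enough there. By continuity, $(G_\delta^*\alpha_1)(\mathcal W)>0$ for small $\delta$.

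Let $P$ be the unit vector field directed by $(G_\delta)_*\mathcal W$ on $G_\delta(W)$ and by $\partial_z$ elsewhere. It is smooth because $\mathcal W=\partial_t$ near $\partial W$, and $\alpha_1(P)>0$. An orbit that enters $G_\delta(W)$ either stays there or leaves on the vertical line along which it came. So $P$ is a plug with four closed orbits. It traps the vertical lines through the image of the open set found in Section 4a, and these form an open set of lines. $\square$

### c) The self-insertion

From here on, use the second choice of $\mathcal W$ and keep the tongues.

Write $y=\delta\rho$. In the coordinates $(x,\rho,z)$, the host over $2\le x\le8$ is the image of $(r,\theta,t)\mapsto(\theta,r,t\theta)$. There $dz(\mathcal W)=xg+t^2\chi$, which is positive. So the image of $\mathcal W$ is a positive multiple of

$$H=\partial_z+\frac{t\chi}{xg+t^2\chi}\,\partial_x,\qquad (r,t)=(\rho,\,z/x).$$

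Extend $H$ by $\partial_z$ to the rest of the slab $2\le x\le8$. It is smooth, it preserves $\rho$, and it does not depend on $\varepsilon$ or $\delta$. Let $\phi^s_H$ be its flow. Take $\varepsilon$ so small that this flow changes $x$ and $z$ by less than $\frac1{10}$ when $|s|\le2\varepsilon$.

Define $\Psi_\delta:W\to\mathbb R^3$ to equal $G_\delta$ except on the flat parts of the tongues. There, set

$$\Psi_\delta(r,\theta,t)=L_\delta\Big(\phi_H^{\,t\,h(\theta)}\big(x_\pm+u,\ \varrho(r,\theta),\ z_\pm\big)\Big),\qquad L_\delta(x,\rho,z)=(x,\delta\rho,z). \tag{4.6}$$

If $|u|\ge\frac12$, then $\varrho<-2$, so $H=\partial_z$ and (4.6) agrees with (4.4). Thus $\Psi_\delta$ is smooth, and it depends smoothly on $\delta\ge0$.

**Lemma 4.2**: *For small $\delta>0$, the conclusions of Lemma 4.1 hold for $\Psi_\delta$, and $(\Psi_\delta^*\alpha_1)(\mathcal W)>0$. The images of the tongues miss the images of the faces $t=\pm2$ of the host.*

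*Proof of Lemma 4.2*: Since $dz(H)=1$, each orbit of $H$ meets the plane $z=z_\pm$ at most once, and transversely. So (4.6) embeds each flat part.

The image of the portion with $|u|\le\frac12$ lies in

$$|x-x_\pm|\le\tfrac35,\qquad |y|\le5\delta,\qquad |z-z_\pm|\le\tfrac1{10}.$$

For small $\delta$, only the host and this same flat part have images that meet this set. With Lemma 4.1, this gives the statement about double points. The set lies where $|z|<2x$, which gives the last assertion.

Finally, on a flat part, $\Psi_0$ has $y=0$, $\kappa=0$ and $z=z_\pm+th(\theta)$. The last identity again uses $dz(H)=1$. So $\Psi_0^*\alpha_1=G_0^*\alpha_1$ on all of $W$. By (4.5), the value of this form on $\mathcal W$ is $hg+kt^2\chi>0$. Positivity persists for small $\delta$ because $W$ is compact. $\square$

Fix such a $\delta$ and write $\Psi=\Psi_\delta$. Let $P$ be the unit vector field directed by $\partial_z$ outside $\Psi(W)$ and by $\Psi_*\mathcal W$ on $\Psi(W)$. At a double point, use the preimage in the tongue.

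This field is smooth. Away from the images of the portions with $|u|\le\frac12$, the reason is the one given for Proposition 2.1. Near those images, $P$ is obtained from the direction of $H$ by a change inside the embedded box (4.6). Near the faces $r=\pm1$ and $t=\pm2$ of that box, $\Psi_*\mathcal W=\Psi_*\partial_t$ is directed by $H$, so the two directions agree there. Lemma 4.2 gives $\alpha_1(P)>0$.

### d) The orbits of P

*Part 1*: This part describes the orbits of $P$ in terms of those of $\mathcal W$ and $\partial_z$. Let $\mathcal A=(-1,1)\times S$ and $W^\circ=\mathcal A\times[-2,2]$. Let $N$ be the disjoint union of $\mathbb R^3$ and $W^\circ$. Let $\mathcal V$ be the vector field on $N$ that equals $\partial_z$ on the first component and $\mathcal W$ on the second.

Assign to each $a\in\mathcal A$ a compact orbit arc $J_a$ of $\mathcal V$ as follows.

- Call $a$ *inner* if it lies in a tongue and $\varrho(a)>-1$. By (4.6), $\Psi(\{a\}\times[-2,2])$ is then the image of an orbit arc of $\mathcal W$ in the interior of the host, on which $r=\varrho(a)$. This arc is $J_a$.
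- For any other $a$, the set $\Psi(\{a\}\times[-2,2])$ is a vertical segment in $\mathbb R^3$. This segment is $J_a$.

By Lemma 4.2, the arcs $J_a$ are pairwise disjoint. Moreover, $\Psi$ and the identity of $\mathbb R^3$ together give a bijection from $N\setminus\bigcup_aJ_a$ to $\mathbb R^3$ that takes the direction of $\mathcal V$ to $P$. An orbit of $P$ therefore follows $\mathcal V$, except for jumps of two kinds:

- *An entry at $a$*: on arriving at the initial point of $J_a$, it jumps to $(a,-2)$.
- *An exit at $a$*: on arriving at $(a,2)$, it jumps to the final point of $J_a$.

There are finitely many jumps in any bounded time interval, because $P$ is transverse to the compact immersed surfaces $\Psi(\{t=\pm2\})$.

Let $a_\pm$ be the points $r=u=0$ of the two tongues. Since $z_\pm=\pm x_\pm$, the arc $J_{a_\pm}$ lies in $O_\pm$. Equation (4.3) gives Kuperberg's radius inequality:

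$$r(a)>\varrho(a)\quad\text{for every inner } a\ne a_\pm. \tag{4.7}$$

*Part 2*: Define the *depth* along an orbit of $P$, up to a constant, by adding $1$ at each entry and subtracting $1$ at each exit. A *block* is a piece of orbit that begins with an entry and ends with the first exit that restores the earlier depth.

**Lemma 4.3**: *A block that begins with an entry at $a$ ends with an exit at $a$, and $r(a)\neq0$.*

*Proof of Lemma 4.3*: Use induction on the number of jumps. The jumps strictly inside the block form a sequence of shorter blocks. Each of these enters and exits at a single $c\in\mathcal A$, so it can be replaced by $J_c$. The result is an unbroken orbit of $\mathcal W$ from $(a,-2)$ to $(a',2)$, where $a'$ is the site of the last exit. Section 4a gives $a'=a$, and (4.2) gives $r(a)\ne0$. $\square$

The replacement of a block by its arc $J_c$ is called *splicing* below.

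**Lemma 4.4**: *Suppose that an entry at $a$ is followed by an entry at $a'$, and that the jumps between them form a sequence of blocks, possibly empty. Then $r(a')>r(a)$. The same holds if an exit at $a'$ is followed in this way by an exit at $a$.*

*Proof of Lemma 4.4*: Splice the intervening blocks. This shows that $J_{a'}$ lies on the orbit of $\mathcal W$ through $(a,-2)$ in the first case, and through $(a,2)$ in the second. So $a'$ is inner and $\varrho(a')=r(a)$. This orbit is not $O_\pm$, so $a'\neq a_\pm$. Now use (4.7). $\square$

*Proof of Proposition 2.2*: It remains to show that $P$ has no closed orbit, that it is a plug, and that it traps a line.

<u>Step 1</u>: Suppose that $P$ has a closed orbit. Parametrize it periodically by $\mathbb R$, and let $d$ be the change of depth in one period.

If $d>0$, let $a_j$ be the site of the last entry from depth $j$ to depth $j+1$. Only blocks separate this entry from the one that defines $a_{j+1}$. By Lemma 4.4, $r(a_j)$ is strictly increasing in $j$. This is impossible, because $a_{j+d}=a_j$.

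If $d<0$, use instead the first exit from depth $j+1$ to depth $j$. The second assertion of Lemma 4.4 gives the same contradiction.

If $d=0$, start at a point of least depth. The jumps in one period then form a sequence of blocks, possibly empty. Splicing them gives a closed orbit of $\mathcal V$, which must be $O_+$ or $O_-$. This orbit contains $J_{a_+}$ or $J_{a_-}$. Away from the spliced arcs it avoids every $J_a$, and the arcs $J_a$ are disjoint. So one of the blocks begins with an entry at $a_+$ or $a_-$. Since $r(a_\pm)=0$, this contradicts Lemma 4.3.

<u>Step 2</u>: Consider an orbit that comes from $z=-\infty$, and give it initial depth $0$. Induction on the jumps shows that it is in the component $\mathbb R^3$ of $N$ when the depth is $0$, and in $W^\circ$ when the depth is positive. Indeed, an entry leads into $W^\circ$, and no exit starts from $\mathbb R^3$. By Lemma 4.3, an exit leads back to the component from which its block was entered.

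If the orbit goes to $z=+\infty$, then it ends at depth $0$, and its jumps form a finite sequence of blocks. Splicing them gives an unbroken vertical line. So $P$ is a plug.

<u>Step 3</u>: In the situation just described, every arc $J_a$ on that vertical line is one of the spliced arcs. So it has $r(a)\ne0$ by Lemma 4.3. Consequently, $P$ traps the vertical line that contains $J_a$ for any $a$ in the host with $r(a)=0$.

The vector field $\Theta_*P$ is the required positive plug. $\square$
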